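\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={33pc,605pt},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{\mathrm d}
\newcommand{\mD}{\mathrm D}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Var}{Var}
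\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Strict convexity and Gaussian fluctuations for FPP]{Strict convexity and Gaussian fluctuations for first passage percolation in the three-dimensional Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study first passage percolation (FPP) on $\bbZ^3$ with passage times given by the exponential of the discrete Gaussian free field. We prove that the limit shape is strictly convex, and that in every direction the distance from $0$ to $x$, centred at the time constant, satisfies a central limit theorem with variance $|x|(\log|x|)^{1+o(1)}$. The fluctuation is identified with the average of the field over a deterministic tube, which gives the exact asymptotics of the variance in terms of the limit shape. No curvature assumption is made. As applications, we show that every geodesic ray has an asymptotic direction, and we determine the error in the shape theorem up to a factor $(\log n)^{o(1)}$.
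\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Strict convexity of the limit shape}
First passage percolation (FPP) describes the large-scale geometry of a metric built from random edge lengths. Once distances are known to grow linearly, three questions dominate the subject: is the limit shape strictly convex, how large are the fluctuations, and what is their limit law? See \cite{ADH} for their history. Andres and Pr\'evost \cite{AP} proved linear growth and a shape theorem for a wide class of environments with long-range correlations, with the Gaussian free field as the leading example. We answer the three questions for the exponential of this field in dimension three, where its correlations are strongest.

Let $G(x)$ be the expected number of visits to $x$ of the simple random walk on $\bbZ^3$ started at $0$, and let $\phi$ be the centred Gaussian field with $\bbE[\phi_x\phi_y]=G(x-y)$. Fix $\beta>0$ and a symmetric function $\mathbf t:\bbR^2\to(0,\infty)$, non-decreasing in each variable, such that
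\begin{equation}\label{eq:hom}
\mathbf t(a+r,b+r)=e^{\beta r}\,\mathbf t(a,b),\qquad a,b,r\in\bbR.
\end{equation}
Each edge $e=\{x,y\}$ has passage time $t_e=\mathbf t(\phi_x,\phi_y)$, and
\[
T(x,y)=\inf_{\pi:x\to y}\sum_{e\in\pi}t_e ,
\]
where $\pi$ runs over the nearest-neighbour paths from $x$ to $y$. For $x,y\in\bbR^3$ we put $T(x,y)=T(\fl x,\fl y)$, with integer parts taken coordinatewise.

The basic examples are $\mathbf t(a,b)=e^{\beta(a+b)/2}$ and $\mathbf t(a,b)=\frac12(e^{\beta a}+e^{\beta b})$. The second is FPP with vertex weights $e^{\beta\phi_x}$, the analogue on $\bbZ^3$ of Liouville FPP. The choice $e^{\beta\min(a,b)}$, after $\phi\mapsto-\phi$, gives the Agmon distance of the random Schr\"odinger operator in \cite[Corollary~1.4]{AP} without the cut-off of its weights at $1$.

By \cite[Theorem~2.2 and Proposition~4.1]{AP}, the time constant
\[
\mu(x)=\lim_{N\to\infty}\frac{\bbE\,T(0,Nx)}N
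\]
is positive for $x\neq0$. It is therefore a norm, and its unit ball is the limit shape, see \cite[Corollary~2.4]{AP}. We measure its convexity by
\begin{equation}\label{eq:omega}
\omega(\delta)=\max\Big\{|a-b|:\ \mu(a)\le1,\ \mu(b)\le 1,\ \mu\big(\tfrac{a+b}2\big)\ge1-\delta\Big\},
\end{equation}
where $|\cdot|$ is the Euclidean norm.

\begin{theorem}\label{thm:convex}
The limit shape is strictly convex. Moreover, there exists $C<\infty$ such that for all sufficiently small $\delta>0$,
\begin{equation}\label{eq:modulus}
\log\frac1{\omega(\delta)}\ \ge\ \log\frac1\delta\,\cdot\,\exp\Big(-C\Big(\log\log\frac1\delta\Big)^{5/9}\Big).
\end{equation}
\end{theorem}

Ergodicity alone gives no such conclusion, since every symmetric convex body is the limit shape of some ergodic environment \cite{HM}. For independent continuous weights strict convexity is a classical conjecture, and a proof for exponentially distributed weights on $\bbZ^2$ has recently been announced in \cite{OAI}. We know of no published result of this kind on $\bbZ^3$, apart from environments constructed to have a prescribed shape.

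\subsection{Gaussian fluctuations of the passage time}
For independent weights the variance of $T(0,x)$ is $O(|x|)$ by \cite{Ke}, and it is sublinear for many distributions \cite{BKS,ADH}. Variance bounds for smooth Gaussian fields with fast decay of correlations were obtained in \cite{De}, and a power saving is known for rotationally invariant models of finite range \cite{BSS,AB}. The order of the variance has not been determined in these works, and the limit law is not expected to be Gaussian. Central limit theorems hold in degenerate situations, such as critical FPP \cite{KZ} and thin cylinders \cite{CD}. With long-range correlations, fluctuation exponents have been studied for directed models whose shape function is quadratic by symmetry \cite{La,DEP}. For FPP in the Gaussian free field, the estimates in \cite{AP,Pr} concern large deviations.

To state our second result, define the \emph{width} of $x\ne0$ by
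\begin{equation}\label{eq:width}
w(x)=\max\Big\{\dist(y,\bbR x):\ \mu(y)+\mu(x-y)\le\mu(x)+\sqrt{\mu(x)}\Big\}.
\end{equation}
Let $P_t$ be the heat kernel of the continuous-time simple random walk with jump rate one, and set
\[
\bar\phi(x)=\int_0^1\big(P_{w(x)^2}*\phi\big)(\fl{tx})\,\md t,
\qquad
\sigma(x)^2=\frac{3\beta^2}{\pi}\,\frac{\mu(x)^2}{|x|}\,\log\frac{|x|}{w(x)} .
\]
The Gaussian variable $\bar\phi(x)$ is an average of $\phi$ over a tube of radius $w(x)$ around the segment $[0,x]$.

\begin{theorem}\label{thm:clt}
\begin{enumerate}
\item[(i)] For every $q<\infty$ there exists $C_q$ such that for all sufficiently large $|x|$,
\begin{equation}\label{eq:expansion}
\big\|T(0,x)-\mu(x)\big(1+\beta\bar\phi(x)\big)\big\|_{L^q}\le C_q\,|x|^{1/2}(\log\log|x|)^{5/9}.
\end{equation}
\item[(ii)] As $|x|\to\infty$, uniformly in the direction,
\[
\Var T(0,x)\sim\sigma(x)^2,\qquad |x|(\log|x|)^{1-o(1)}\le\sigma(x)^2\le C|x|\log|x|,
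\]
and
\[
\frac{T(0,x)-\mu(x)}{\sigma(x)}\longrightarrow \cN(0,1)\quad\text{in law and in the sense of moments.}
\]
\item[(iii)] For a dense set of directions $u$, the variance of $T(0,nu)$ is of exact order $n\log n$.
\end{enumerate}
\end{theorem}

In particular the variance is superlinear, and $\bbE T(0,x)-\mu(x)$ is negligible compared with the standard deviation. In a direction where $\mu$ is twice differentiable with non-degenerate curvature, $w(x)$ has order $|x|^{3/4}$, and the logarithm in $\sigma(x)^2$ is asymptotic to $\frac14\log|x|$.

We record two consequences. For independent weights the first was derived by Newman \cite{Ne} from an unproved curvature hypothesis. The second quantifies the shape theorem of \cite{AP} for the present model.

\begin{coro}\label{cor:app}
\begin{enumerate}
\item[(i)] Almost surely, every geodesic ray has an asymptotic direction, and every direction is the asymptotic direction of a geodesic ray from the origin.
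\item[(ii)] As $n\to\infty$, we have $\ \bbE\max_{\mu(x)\le n}|T(0,x)-\mu(x)|=\sqrt n\,(\log n)^{1+o(1)}$.
\end{enumerate}
\end{coro}

\begin{remark}
We expect the variance to have order $|x|\log|x|$ in all directions, but prove this only for the directions in Theorem~\ref{thm:clt}-(iii). The proofs rely on \eqref{eq:hom}, so they do not cover the level-set weights $\mathbf 1_{\{\phi_x<h\}}$ of \cite[Theorem~1.2]{AP}.
\end{remark}

\subsection{Links between convexity and fluctuations}
Fluctuation bounds are usually deduced from assumptions on the limit shape. Here \eqref{eq:expansion} is proved first, with no information on $\mu$, and strict convexity is deduced from it.

Write $n=\mu(x)$. By \eqref{eq:hom}, the gradient of $T(0,x)$ with respect to $\phi$ is $\beta$ times the occupation measure of the geodesic. Since $G$ decays like the inverse distance, each dyadic scale of the field can contribute $O(n)$ to the variance. The scales above $w(x)$ do not distinguish the geodesic from a segment, and they produce $\bar\phi(x)$. For suitably averaged passage times, all scales below $w(x)$ together contribute only $O(n\log\log n)$. A renormalization argument transfers this bound to point-to-point times and to their means.

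Now suppose that the limit shape has an almost flat piece, with $x$ in its middle and $y$ at its end. Then $w(y)$ is much smaller than $w(x)$, so the tube of $x$ contains a large number $k$ of well separated translates of the tube of $y$. Their passage times differ by Gaussian variables with variance of order $n\log k$, and the fastest one gains an amount of order $\sqrt n\log k$. Each of them can be used as part of a route in direction $x$, so this gain cannot exceed the error term in \eqref{eq:expansion}. This bounds $k$ and leads to \eqref{eq:modulus}.

Several ingredients come from earlier work. The bound on the small scales combines the averaging over translations of \cite{BKS} with Talagrand's hypercontractive method \cite{Ta}, in the semigroup form of \cite{Ch}. Our treatment of the mean is a variant of Alexander's convex hull approximation \cite{Al}. Inductive bounds on passage times between boxes are used in \cite{BSS,AB}, where rotational invariance supplies the boxes. We construct them instead from caps of minimal volume, as in \cite{ELR} and in the centred sections of \cite{Ca}. Lalley \cite{Lal} showed that straightness of geodesics and a mean-zero limit law would imply strict convexity, and trials along parallel strips are used in \cite{OAI} to exclude corners.

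Section~\ref{sec:apriori} contains estimates which are accurate up to powers of $\log n$. In Section~\ref{sec:expansion} we improve them and prove \eqref{eq:expansion}. The remaining statements are proved in Section~\ref{sec:convex}. The letters $c,C$ stand for positive constants whose values may vary. They depend only on $\mathbf t$ and, in bounds on $\|\cdot\|_q=\|\cdot\|_{L^q}$, on $q$. We write $a\asymp b$ if $c\le a/b\le C$.

\section{A priori estimates}\label{sec:apriori}
From now on $n$ is a large parameter, and
\[
L=\log\log(n+e^{10}),\qquad \Delta=\log^3n .
\]
An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-M})$ for every $M$. The passage times, linear functionals and gradients that we integrate have all moments bounded polynomially in $n$. By H\"older's inequality, such a complement therefore contributes $O(1)$ to the moment bounds below, and we ignore it there.

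Let $B(z,r)$ be the $\ell^\infty$-ball with centre $z$ and radius $r$, and $B(r)=B(0,r)$. Put $h(x)=\bbE T(0,x)$. By stationarity and subadditivity, $h(x)/\mu(x)\to1$ as $|x|\to\infty$, and
\begin{equation}\label{eq:h}
|\bbE T(a,b)-h(b-a)|\le C,\qquad h(x+y)\le h(x)+h(y)+C,\qquad h\ge\mu-C .
\end{equation}

\subsection{Gaussian tools}
We use the standard random walk estimates (see \cite{LL})
\begin{equation}\label{eq:heat}
G(z)=\frac{3}{2\pi|z|}+O(|z|^{-2}),\qquad
P_t(z)+\sqrt t\,|\nabla P_t(z)|\le Ct^{-3/2}\Big(1+\frac{|z|}{\sqrt t}\Big)^{-5}\quad(t\ge\tfrac12).
\end{equation}
For $s\ge1$ let $G_{>s}=\int_{s^2}^\infty P_t\,\md t$ and $G_{<s}=G-G_{>s}$. Then
\begin{equation}\label{eq:Gs}
0\le G_{>s}\le \frac Cs,\qquad 0\le G_{<s}(z)\le\frac C{1+|z|}\Big(1\wedge\frac s{1+|z|}\Big).
\end{equation}
On an extended probability space we can write $\phi=\psi+\xi$, where $\psi$ and $\xi$ are independent centred Gaussian fields with covariances $G_{>s}$ and $G_{<s}$. We call this the \emph{decomposition at scale $s$}.

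For signed measures on $\bbZ^3$ set $\cI_s(\alpha,\alpha')=\sum_{y,z}\alpha(y)\alpha'(z)G_{>s}(y-z)$ and $\cI_s(\alpha)=\cI_s(\alpha,\alpha)$. A measure $\nu$ is \emph{$s$-thin} if $\nu(B(z,r))\le Cr$ for all $z$ and all $r\ge s$. We write $\lambda_y$ for the occupation measure of $\fl{ty}$, $t\in[0,1]$.

\begin{lemma}\label{lem:pot}
\begin{enumerate}
\item[(i)] Let $1\le s,\rho\le C|y|$, and let $v\in\bbZ^3$ satisfy $\dist(v,\bbR y)\ge\rho$. Then
\[
\cI_s(\lambda_y)=\frac3{\pi|y|}\Big(\log\frac{|y|}s+O(1)\Big),\qquad
\cI_s\big(\lambda_y,\lambda_y(\cdot-v)\big)\le\frac3{\pi|y|}\Big(\log\frac{|y|}\rho+C\Big).
\]
\item[(ii)] Let $\nu$ and $\lambda$ be the occupation measures of $\gamma:[0,t_1]\to\bbZ^3$ and of $\fl{a+tu}$, $t\in[0,t_2]$, where $|u|\asymp1$ and $t_1,t_2\le m$. Suppose that $\nu$ is $s$-thin, that $|t_1-t_2|\le D$, and that $|\gamma(t)-a-tu|\le D$ for all $t$. Then
\[
\cI_s(\nu-\lambda)\le Cm\big(1+\log_+(D/s)\big).
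\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:heat} and \eqref{eq:Gs}, $G_{>s}(z)=\frac3{2\pi|z|}+O(s|z|^{-2})$ for $|z|\ge s$, and $G_{>s}\le C/s$. Integrating over pairs of points of the segment gives the first formula. The second follows in the same way from $G_{>s}\le G$.

(ii) We may assume $D\ge s$. We have $\cI_s(\alpha)=\int_{s^2}^\infty\|P_{t/2}*\alpha\|_{\ell^2}^2\,\md t$. If $\alpha$ is $s$-thin with mass $M$, the integrand is at most $CM\min(t^{-1},Mt^{-3/2})$ by \eqref{eq:heat}. This controls the range $t\le D^2$, and also the mass accumulated after time $t_1\wedge t_2$. So suppose that $t_1=t_2$ and $t\ge D^2$. The gradient bound in \eqref{eq:heat} gives
\[
|P_{t/2}*(\nu-\lambda)|(z)\le CDt^{-2}\int_0^{t_1}\Big(1+\frac{|z-a-ru|}{\sqrt t}\Big)^{-5}\md r .
\]
The right-hand side has supremum at most $CDt^{-3/2}$ and sum at most $CDmt^{-1/2}$. The integral of their product over $t\ge D^2$ is at most $Cm$.
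\end{proof}

Let $F$ be a function of a Gaussian field, and let $|\mD F|$ be the Cameron--Martin norm of its Malliavin derivative. Thus $|\mD F|^2$ is the quadratic form of the covariance evaluated at the gradient of $F$. Let $W,W'$ be independent copies of the field, and let $(W_\theta,W'_\theta)$ be the rotation of this pair given by $W_\theta=W\sin\theta+W'\cos\theta$ and $W'_\theta=\partial_\theta W_\theta$. The formula of Maurey and Pisier \cite{Pi},
\[
F(W)-F(W')=\int_0^{\pi/2}\nabla F(W_\theta)\cdot W'_\theta\,\md\theta ,
\]
and the independence of $W_\theta$ and $W'_\theta$ give, for $q,k\ge2$,
\begin{gather}
\|F-\bbE F\|_q\le C\sqrt q\,\big\||\mD F|\big\|_q,\label{eq:G1}\\
\bbE\max_{i\le k}\big(F_i(W)-F_i(W')\big)\le C\sqrt{\log k}\ \bbE\max_{i\le k}|\mD F_i|,\label{eq:G2}
\end{gather}
with an absolute constant $C$. Splitting the integrand according to whether $|\mD F(W_\theta)|\le\Sigma$ also shows that, for $\Sigma\ge1$,
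\begin{equation}\label{eq:G3}
|\mD F|\le\Sigma\ \text{ w.o.p.}\quad\Longrightarrow\quad|F-\bbE F|\le C\Sigma\log n\ \text{ w.o.p.}
\end{equation}

\subsection{The energy of geodesics}
Monotonicity and \eqref{eq:hom} imply that $\log\mathbf t$ is $\beta$-Lipschitz for the supremum norm, and that $\partial_1\mathbf t+\partial_2\mathbf t=\beta\mathbf t$ almost everywhere. The gradient of the passage time of a path is therefore $\beta\nu$, where the positive measure $\nu$ is obtained by dividing the mass $t_e$ of each edge between its two endpoints. We parametrize the path as a function $\gamma$ of time, with values in $\bbZ^3$, so that $\nu$ is its occupation measure.

Geodesics exist almost surely by the next lemma. Restricting paths to a box and letting the box grow shows that the passage time between two bounded sets is Malliavin differentiable. Its gradient is almost surely $\beta\nu$, where $\nu$ is the occupation measure of any geodesic.

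\begin{lemma}\label{lem:energy}
Let $r_0=\exp((\log n)^{2/3})$. The following holds w.o.p.\ for all $a,b\in B(n^2)$. We have $T(a,b)\le C(|a-b|\vee\sqrt n)$, and geodesics from $a$ to $b$ exist. With $m=T(a,b)\vee\sqrt n$, each of them has at most $Cm\log n$ edges, all of weight at most $n^{1/300}$. Its occupation measure $\nu$ is $r_0$-thin, and
\begin{equation}\label{eq:small}
\sum_z\nu(z)\,\nu(B(z,r))\le Cmr(\log n)^{1/3}\qquad\text{for all }r\ge1 .
\end{equation}
Consequently $|\mD T(a,b)|^2\le Cm\log n$.
\end{lemma}

\begin{proof}
All weights in $B(n^5)$ are w.o.p.\ at most $n^{1/300}$. Let $X$ be the total weight of $r$ consecutive edges on a coordinate line. Since $\|t_e\|_q\le e^{Cq}$, \eqref{eq:G1} and Minkowski's inequality give $\|X-\bbE X\|_q\le e^{Cq}r^{2/3}$, with $C$ independent of $q\ge2$. Choosing $q=c\log(Mr)$, we find
\begin{equation}\label{eq:line}
\bbP(X>Mr)\le\exp\big(-c\log^2(Mr)\big)\qquad\text{for }M\ge C .
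\end{equation}
Let $Z(z,r)$ be three times the largest weight of an axis-parallel segment in $B(z,2r)$. It bounds the distance between any two points of this ball, so $\nu(B(z,r))\le Z(z,r)$ for every geodesic. By \eqref{eq:line}, w.o.p.\ $Z(z,r)\le Cr$ for all $z\in B(n^4)$ and $r_0\le r\le n^4$. This bounds $T(a,b)$, and gives thinness once the length of geodesics is controlled.

For the rest we use a lattice animal bound, in the spirit of \cite{CGGK}. Write $\phi=\chi*W$, where $W$ is an i.i.d.\ standard Gaussian field and $\chi=\pi^{-1/2}\int_0^\infty t^{-1/2}P_t\,\md t$. Then $0\le\chi(z)\le C(1+|z|)^{-2}$. Let $\phi'$ be obtained by restricting $\chi$ to $B(r_1)$, where $r_1=\lceil\log^4n\rceil$. As $\Var(\phi_z-\phi'_z)\le C/r_1$, w.o.p.\ $|\phi-\phi'|\le1$ on $B(n^5)$. The weights built from $\phi$ and $\phi'$ then agree there up to a factor $e^\beta$. The bound \eqref{eq:line} holds for $\phi'$ as well, since its covariance is at most $G$.

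Suppose that each site $z$ is declared bad according to the values of $W$ in $B(z,R)$, with probability at most $K^{-3}$, where $1\le K\le n^{1/10}$. We claim that w.o.p., for every $N\ge\sqrt n$,
\begin{equation}\label{eq:animal}
\text{each path of at most $N$ edges starting in $B(n^2)$ has at most $CR^3N/K$ bad sites.}
\end{equation}
Indeed, such a path is covered by a connected union of at most $CN/K$ cubes of a grid of side $K$. There are at most $Cn^6e^{CN/K}$ such unions. Split $\bbZ^3$ into $(2R+1)^3$ sublattices, on each of which the sites are bad independently. In a given union and sublattice, the expected number of bad sites is at most $CN/K$. The exponential Markov inequality and a union bound prove \eqref{eq:animal}.

First call $z$ bad if $e^{\beta\phi'_z}<1/\log n$, and take $R=r_1$, $K=r_1^4$. By \eqref{eq:animal}, a self-avoiding path of $N\in[\sqrt n,n^3]$ edges starting in $B(n^2)$ has passage time at least $cN/\log n$. This proves that geodesics exist and have at most $Cm\log n$ edges.

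Next take dyadic $r\le r_0$ and $M\in[(\log n)^{1/3},n^{1/200}]$, and call $z$ bad if $Z(z,r)$, computed from $\phi'$, exceeds $Mr$. By \eqref{eq:line} we may take $R=3rr_1$ and $K=(Mrr_1)^{10}$. The sites where this quantity lies in $(Mr,2Mr]$ thus contribute at most
\[
C(Mr)^2\,R^3\,\frac{m\log n}K\le\frac{Cm}M
\]
to the sum in \eqref{eq:small}. Larger values of $M$ do not occur, and the remaining sites contribute at most $Cmr(\log n)^{1/3}$. Summing over $M$ proves \eqref{eq:small} for $r\le r_0$. For larger $r$ it follows from thinness.

Finally, $|\mD T(a,b)|^2\le C\sum_r r^{-1}\sum_z\nu(z)\nu(B(z,r))$, where $r$ is dyadic. The terms with $r\le r_0$ add up to at most $Cm\log n$ by \eqref{eq:small}. Each of the other terms is at most $C\min(m,m^2/r)$.
\end{proof}

\subsection{Approximation of the mean}
Call $\varphi:[1,\infty)\to[1,\infty)$ \emph{admissible} if it is non-decreasing and $\varphi(n)/n^{1/4}$ is non-increasing. The next lemma turns a bound on the cost of splitting one vector into a bound on $h-\mu$, without logarithmic loss.

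\begin{lemma}\label{lem:alex}
Let $\varphi$ be admissible. Suppose that for every $x$ with $n=\mu(x)\ge n_0$ there exist $\theta>0$ and $y_1,y_2$ with $\mu(y_i)\in[n/3,2n/3]$ such that
\begin{equation}\label{eq:split}
x=\theta(y_1+y_2),\qquad\theta\big(h(y_1)+h(y_2)\big)\le h(x)+\sqrt n\,\varphi(n).
\end{equation}
Then $h(x)\le\mu(x)+C\sqrt n\,\varphi(n)$ whenever $n=\mu(x)\ge1$. The constant depends on $n_0$ but not on $\varphi$.
\end{lemma}

\begin{proof}
Increase $n_0$ so that $h\ge\mu/2$ on $\{\mu\ge n_0/3\}$. Let $n=\mu(x)\ge16n_0$ and $m=n/16$. If $\varphi(m)>\sqrt m$, the bound for $x$ is trivial, so assume otherwise.

Start from $x=N^{-1}(Nx)$ with $N$ large, and use \eqref{eq:split} repeatedly to split all vectors of norm greater than $m$. This ends with $x=\sum_i\alpha_iy_i$, where $\alpha_i>0$ and $\mu(y_i)\in[m/3,m]$. Put $\delta(r)=20\varphi(m)(mr)^{-1/4}$. Splitting a vector of norm $r$ multiplies its contribution to $\sum\alpha_ih(y_i)$ by at most
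\[
\exp\big(2\varphi(r)/\sqrt r\big)\le\exp\big(\delta(2r/3)-\delta(r)\big).
\]
Hence $\sum\alpha_ie^{-\delta(\mu(y_i))}h(y_i)$ never increases. For $N$ large, the final representation satisfies
\[
\sum_i\alpha_ih(y_i)\le e^{\delta(m/3)}\frac{h(Nx)}N\le n+C\sqrt n\,\varphi(n).
\]
The middle expression is also at most $Cn$, so $\sum\alpha_i\le C$.

By Carath\'eodory's theorem for the cone generated by the vectors $(y_i,h(y_i))\in\bbR^4$, we may assume that there are at most four terms. Let $x'=\sum(\alpha_i-\fl{\alpha_i})y_i$, so that $\mu(x')\le n/4$. By \eqref{eq:h},
\[
h(x)\le\sum_i\fl{\alpha_i}h(y_i)+h(x')+C\le\sum_i\alpha_ih(y_i)+h(x')-\mu(x')+C .
\]
Thus $g(n)=\sup_{\mu(x)\le n}(h(x)-\mu(x))$ satisfies $g(n)\le g(n/4)+C\sqrt n\varphi(n)$. Iterating completes the proof.
\end{proof}

\begin{prop}\label{prop:crude}
We have $h(x)\le\mu(x)+C\sqrt n\log^2n$ for $n=\mu(x)\ge2$. Moreover, w.o.p.,
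\begin{equation}\label{eq:crude}
|T(a,b)-\mu(b-a)|\le C\big(|b-a|\vee\sqrt n\big)^{1/2}\log^2n\qquad\text{for all }a,b\in B(n^2).
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:energy}, \eqref{eq:G3} and a union bound, \eqref{eq:crude} holds with $h$ in place of $\mu$. Regard a geodesic from $0$ to $x$ as a curve along the edges, and choose a point $y$ on it with $\mu(y)=n/2$. Since $T(0,x)=T(0,y)+T(y,x)$, with positive probability
\[
h(y)+h(x-y)\le h(x)+C\sqrt n\log^2n .
\]
This also forces $\mu(x-y)=n/2+o(n)$. So \eqref{eq:split} holds with $\theta=1$ and $\varphi(n)=C\log^2(n+e^{10})$. Lemma~\ref{lem:alex} gives the first claim, and \eqref{eq:crude} follows.
\end{proof}

\section{Expansion of the passage time}\label{sec:expansion}

\subsection{Frames and main estimates}
Fix $x$ with $n=\mu(x)$ large, and write $w=w(x)$. We first choose affine coordinates in which the directions that are almost as fast as $x$ form a cone of aperture comparable to one.

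\begin{lemma}\label{lem:frame}
There exist $p\in\bbR^3$ with $\max_{\mu(y)\le1}p\cdot y=1$ and a symmetric convex body $S$ in the plane $p^\perp$ with the following properties. Put $\cE(y)=\mu(y)-p\cdot y\ge0$, and let $|\cdot|_S$ be the norm on $p^\perp$ with unit ball $S$. Then $\cE(x)\le2\sqrt n$, and $\mu(x+z)\le n+\sqrt n$ for $z\in S$. For $y=\tau x+z$ with $z\in p^\perp$,
\begin{gather}
\cE(y)\le3\tau\sqrt n\quad\text{if }|z|_S\le\tau,\label{eq:F1}\\
|z|_S\le2\tau_++4\cE(y)/\sqrt n,\qquad \tau\ge-\cE(y)/n .\label{eq:F2}
\end{gather}
Moreover, $S$ contains a disc of radius $c\sqrt n$ around $0$, and $\diam S\asymp w\le Cn$.
\end{lemma}

\begin{proof}
Let $K=\{\mu\le n+\sqrt n\}$. Choose $p$, normalized as stated, to minimize the volume of $K\cap\{y:p\cdot y\ge p\cdot x\}$. The minimum is less than half the volume of $K$, so $p\cdot x>0$. Let $S_0=(K-x)\cap p^\perp$. The derivative of the volume in a direction $p'$ is proportional to $\int_{S_0}p'\cdot z\,\md z$, so $S_0$ has centroid $0$. For a planar convex body this implies $-S_0\subset2S_0$. We set $S=S_0\cap(-S_0)$. Then $S\subset S_0\subset2S$, and $S$ contains a disc of radius $c\sqrt n$.

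Take $v$ with $\mu(v)=p\cdot v=1$. Then $z=(p\cdot x)v-x\in S_0$, so $x-z/2\in K$. Since $x=\frac13(x+z)+\frac23(x-z/2)$, we get $n\le\frac13p\cdot x+\frac23(n+\sqrt n)$. This says that $\cE(x)\le2\sqrt n$.

The function $\cE$ is convex and positively homogeneous, and
\[
S_0=\{z\in p^\perp:\ \cE(x+z)\le\cE(x)+\sqrt n\}.
\]
This gives \eqref{eq:F1}. If $z\in r\,\partial S_0$ and $0\le\tau\le r$, it also gives $\cE(y)\ge r\sqrt n$, which proves \eqref{eq:F2} for $\tau\ge0$. For $\tau<0$ we have $\cE(y)\ge2|\tau|\,p\cdot x\ge|\tau|n$. Hence $\cE(z)\le\cE(y)+|\tau|\cE(x)\le2\cE(y)$, and \eqref{eq:F2} follows from $\cE(z)\ge\frac12|z|_S\sqrt n$.

For $z\in S$ the point $y=(x+z)/2$ satisfies the constraint in \eqref{eq:width}. Conversely, that constraint implies $\cE(y)+\cE(x-y)\le3\sqrt n$, and hence $|z|_S\le C$ for $y=\tau x+z$ by \eqref{eq:F2}. As the angle between $x$ and $p^\perp$ is bounded below, $w\asymp\diam S$.
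\end{proof}

We call $(p,S)$ the \emph{frame} of $x$. For $y=\tau x+z$ as above, set $\tau(y)=\tau$ and $|y|_*=\max(|\tau|,|z|_S)$. Let
\[
\cB_\eps(a)=\{y:|y-a|_*\le\eps\},\qquad \hat h(y)=h(y)-p\cdot y\ \ge\ \cE(y)-C .
\]
Let $u=x/n$, and let $\phi=\psi+\xi$ be the decomposition at scale $w$. Define
\[
\ell(a)=p\cdot a+\beta\int_0^{p\cdot a}\psi(\fl{tu})\,\md t,\qquad R(a,b)=T(a,b)-\ell(b)+\ell(a).
\]
The reduced passage time $R$ satisfies the triangle inequality, with equality along geodesics, and $|\bbE R(a,b)-\hat h(b-a)|\le C$. Finally, put
\[
U_\kappa(a)=\sup\big\{R(a',b')_+:\ a'\in\cB_{\kappa/8}(a),\ b'\in\cB_{\kappa/8}(a+\kappa x)\big\}.
\]

\begin{prop}\label{prop:main}
Suppose that $A\in[\sqrt L,\Delta]$ satisfies
\begin{equation}\label{eq:H}
h(y)\le\mu(y)+A\sqrt{\mu(y)}\qquad\text{whenever }1\le\mu(y)\le2n .
\end{equation}
Then the following hold for every $q<\infty$, with constants independent of $A$.
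\begin{enumerate}
\item[(i)] If $\Delta^{-2}\le\kappa\le1$ and $|a|_*\le2\Delta$, then $\|U_\kappa(a)\|_q\le CA\sqrt{\kappa n}$.
\item[(ii)] Let $\Delta^{-2}\le\eps\le1/20$, $|a|_*,|b|_*\le\Delta$, $\tau(b-a)\le3$ and $\cE(b-a)\le\Delta\sqrt n$. There exists a random variable $Y\ge0$ with $\|Y\|_q\le C\sqrt n\,(\sqrt L+A\sqrt\eps)$ such that
\[
R(a',b')\ge\hat h(b-a+80\eps x)-Y\qquad\text{for all }a'\in\cB_\eps(a),\ b'\in\cB_\eps(b).
\]
\end{enumerate}
\end{prop}

For small $\eps$ the error in (ii) no longer depends on $A$, and this will allow us to improve \eqref{eq:H}. We draw the consequences of Proposition~\ref{prop:main} first and prove it in Subsections~\ref{sec:gates} and~\ref{sec:renorm}. Both parts use a rough localization of geodesics.

\begin{lemma}\label{lem:conf}
The following holds w.o.p. Let $|a|_*,|b|_*\le4\Delta$ and $\tau(b-a)\le5$, and suppose that $T(a,b)\le p\cdot(b-a)+3\Delta\sqrt n$. Then $|T(a,b)-p\cdot(b-a)|\le3\Delta\sqrt n$, and every geodesic $\gamma$ from $a$ to $b$ satisfies
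\begin{equation}\label{eq:conf}
|\gamma(t)|_*\le C\Delta,\qquad|\gamma(t)-(p\cdot a+t)u|\le Cw|\gamma(t)|_*+C\Delta\sqrt n .
\end{equation}
This applies to $(a,b)=(0,x)$, and every geodesic from $0$ to $x$ lies in
\[
\cY=\{y:\ \cE(y)+\cE(x-y)\le\Delta\sqrt n/10\}\subset\{y:\ |y|_*\le\Delta,\ -1\le\tau(y)\le2\}.
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:crude}. By Lemma~\ref{lem:energy} and \eqref{eq:crude}, a point $y=\gamma(t)$ is within distance $Cn$ of $a$ and $b$. It satisfies $|t-\mu(y-a)|\le C\sqrt n\log^2n$ and
\[
\cE(y-a)+\cE(b-y)\le T(a,b)-p\cdot(b-a)+C\sqrt n\log^2n .
\]
Hence $|t-p\cdot(y-a)|\le C\Delta\sqrt n$, and $|y|_*\le C\Delta$ by \eqref{eq:F2}. Since $|y-(p\cdot y)u|\le Cw|y|_*$, we obtain \eqref{eq:conf}. For $(a,b)=(0,x)$ the right-hand side above is at most $C\sqrt n\log^2n$. The stated inclusion follows from \eqref{eq:F2}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:clt}-(i)}
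Assume \eqref{eq:H}, let $\eps$ be as in Proposition~\ref{prop:main}-(ii), and for $b\in\cY$ put
\[
y_1(b)=b+80\eps x,\qquad y_2(b)=x-b+80\eps x,\qquad H(b)=\hat h(y_1(b))+\hat h(y_2(b)).
\]
By \eqref{eq:F2},
\begin{equation}\label{eq:Hlow}
H(b)\ge\tfrac14\sqrt n\,(|b|_*-C).
\end{equation}
Applying Proposition~\ref{prop:main}-(ii) to the pairs $(0,b)$ and $(b,x)$ gives $Y_b\ge0$ with $\|Y_b\|_q\le C\sqrt n(\sqrt L+A\sqrt\eps)$ such that
\begin{equation}\label{eq:visit}
R(0,x)\ge H(b)-Y_b\quad\text{if a geodesic from $0$ to $x$ meets }\cB_\eps(b).
\end{equation}

\begin{prop}\label{prop:mean}
We have $h(x)\le\mu(x)+C\sqrt n\,L^{5/9}$ for $n=\mu(x)\ge1$.
\end{prop}

\begin{proof}
Suppose that $h\le\mu+\sqrt\mu\,\varphi(\mu)$ on $\{\mu\ge1\}$ for an admissible $\varphi\ge\sqrt L$. We show that the same bound holds with $\varphi$ replaced by the admissible function $C_1\sqrt L\,\varphi^{1/10}$, where $C_1\ge1$ does not depend on $\varphi$. Starting from Proposition~\ref{prop:crude}, the iterates converge pointwise to $(C_1\sqrt L)^{10/9}$, which proves the claim.

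By Proposition~\ref{prop:crude}, \eqref{eq:H} holds for large $n$ with $A=\min(2\varphi(n),\Delta)$. Take $\eps=A^{-2}$ and $q=128$, so that $\|Y_b\|_q\le C\sqrt{nL}$. Let $\cN$ be a maximal $\eps$-separated subset of $\cY\cap\{\tau=1/2\}$ for the norm $|\cdot|_*$, chosen to contain $x/2$. For $t\ge1$ it has at most $C(t/\eps)^2$ points of norm at most $t$.

Let $H_*=\min_\cN H$. By \eqref{eq:H}, $H_*\le H(x/2)\le CA\sqrt n$. So \eqref{eq:Hlow} gives $H(b)-H_*\ge\sqrt n|b|_*/8$ when $|b|_*\ge C_2A$, for a suitable constant $C_2$. A geodesic from $0$ to $x$ crosses the plane $\{\tau=1/2\}$, so by Lemma~\ref{lem:conf} and \eqref{eq:visit}, w.o.p.
\[
R(0,x)\ge H_*-\max_{b\in\cN}\big(Y_b+H_*-H(b)\big)_+ .
\]
We treat separately the points with $|b|_*\le C_2A$ and the dyadic shells beyond them. In the shells we use $(Y-t)_+\le Y^2/t$. The expectation of the maximum is then at most
\[
C(A/\eps)^{2/q}\sqrt{nL}+C\sum_{j\ge0}\frac{(2^jA/\eps)^{4/q}\,nL}{2^jA\sqrt n}\le CA^{1/10}\sqrt{nL},
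\]
where we used $A\ge\sqrt L$. Hence $H_*\le\hat h(x)+CA^{1/10}\sqrt{nL}$.

Let $y_1,y_2$ correspond to a minimizing point, and let $\theta=(1+160\eps)^{-1}$. Then $x=\theta(y_1+y_2)$, and $\mu(y_i)=n/2+o(n)$ uniformly in $\varphi$, because $\eps\le1/L$. Since $H_*\ge-C$,
\[
\theta\big(h(y_1)+h(y_2)\big)=p\cdot x+\theta H_*\le h(x)+C\sqrt{nL}\,\varphi(n)^{1/10}.
\]
Lemma~\ref{lem:alex} now gives the required improvement.
\end{proof}

Thus \eqref{eq:H} holds with $A=CL^{5/9}$. We use this value in the rest of this subsection and in Section~\ref{sec:convex}.

\begin{proof}[Proof of Theorem~\ref{thm:clt}-(i)]
Proposition~\ref{prop:main} with $\kappa=1$ and $\eps=1/20$ gives
\begin{equation}\label{eq:Rq}
\|R(0,x)\|_q\le CA\sqrt n .
\end{equation}
As $|n-p\cdot x|\le2\sqrt n$, the variable $\ell(x)$ differs from $n+\beta n\int_0^1\psi(\fl{tx})\,\md t$ by $O(\sqrt n)$ in $L^q$. Comparing covariances with $\phi$ shows that $\bbE[\psi\,|\,\phi]=P_{w^2}*\phi$. Conditioning on $\phi$ in \eqref{eq:Rq} therefore yields \eqref{eq:expansion}.
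\end{proof}

We also need a localization of geodesics without the factor $\Delta$.

\begin{coro}\label{cor:conf}
There exists a random variable $\cD\ge1$ with $\bbE\cD\le CA^2$ such that w.o.p.\ every geodesic $\gamma$ from $0$ to $x$ satisfies $|\gamma(t)-tu|\le Cw\cD+C\Delta\sqrt n$ for all $t$.
\end{coro}

\begin{proof}
Take $\eps=1/20$, and let $\cN$ be a maximal $\eps$-separated subset of $\cY$. It has at most $Ct^2$ points of norm at most $t$, for $t\ge1$. Let $\cD-1$ be the largest norm of a point $b\in\cN$ with $H(b)\le R(0,x)+Y_b$, and $\cD=1$ if there is none. By \eqref{eq:Hlow} and \eqref{eq:Rq}, a point with $|b|_*\ge A^2$ has this property with probability at most $C(A/|b|_*)^8$. Summing over $b$ gives $\bbE\cD\le CA^2$. By \eqref{eq:visit}, w.o.p.\ $|\gamma(t)|_*\le\cD$ for all $t$, and we conclude with \eqref{eq:conf}.
\end{proof}

\subsection{Passage times between gates}\label{sec:gates}
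A \emph{gate} is a planar set $a+\eps S$. The function $\ell$ is constant on each gate. Let $V$ be uniformly distributed on $\cB_{\eps/2}(0)$, and let $v=\fl V$. For $\eps\ge n^{-1/5}$ we have $|v|_*\le\eps$, because $S$ contains a disc of radius $c\sqrt n$. Writing $\mathrm{av}_v$ for the average over $v$, we set
\[
\bar R_\eps(a,b)=\mathrm{av}_v\,\min\big\{R(a',b'):\ a'\in a+v+\eps S,\ b'\in b+v+\eps S\big\}.
\]
The following estimate does not use \eqref{eq:H}.

\begin{lemma}\label{lem:gates}
Let $n^{-1/5}\le\eps\le\kappa\le1$ and $|a|_*,|b|_*\le3\Delta$. Suppose that $0\le\tau(b-a)\le5\kappa$ and $\cE(b-a)\le2\Delta\sqrt n$. Then, for every $q<\infty$,
\[
\big\|\bar R_\eps(a,b)-\bbE\bar R_\eps(a,b)\big\|_q^2\le C\kappa n\big(L+\log(1/\eps)\big).
\]
\end{lemma}

\begin{proof}
Put $F=\bar R_\eps(a,b)-\bbE\bar R_\eps(a,b)$, $m=6\kappa n$ and $\rho=\eps w\ge n^{1/4}$. Let $\nu_v$ be the occupation measure of a geodesic between the two gates shifted by $v$. Let $\lambda^v$ be the occupation measure of $\fl{tu}$ for $t$ between $p\cdot(a+v)$ and $p\cdot(b+v)$. Denote their averages over $v$ by $\bar\nu$ and $\bar\lambda$. The gradient of $F$ is $\beta(\bar\nu-\bar\lambda)$ with respect to $\psi$, and $\beta\bar\nu$ with respect to $\xi$.

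\emph{Step 1: bounds on the gradient.} By \eqref{eq:crude}, w.o.p.\ each of these geodesics has passage time at most $p\cdot(b-a)+3\Delta\sqrt n\le m$. By Lemmas~\ref{lem:energy} and~\ref{lem:conf}, we can apply Lemma~\ref{lem:pot}-(ii) with $s=w$ and $D=C\Delta w$. By convexity, w.o.p.
\begin{equation}\label{eq:coarse}
\cI_w(\bar\nu-\bar\lambda)\le CmL .
\end{equation}
For dyadic $r\ge1$, let $Q$ range over a partition of $\bbZ^3$ into cubes of side $r$. Put $M_r=(\log n)^{1/3}$ for $r\le r_0$ and $M_r=1$ otherwise. By Lemma~\ref{lem:energy}, w.o.p.
\begin{equation}\label{eq:L2}
\sum_Q\bar\nu(Q)^2\le CmrM_r .
\end{equation}

Next let $r\le\rho$, and write $V=\tau x+z$. The components $\tau$ and $z$ are independent and uniform. The coordinate of $z$ along a diameter of $S$ has a density which is concave on its support, and hence at most $C/\rho$. It follows that for every $y\in\bbZ^3$, the probability that $y+v\in Q$ is at most $Cr^2/(\eps n\rho)$. This probability vanishes unless $y$ is within distance $C\eps n$ of $Q$. By stationarity and thinness,
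\[
\bbE\bar\nu(Q)=\mathrm{av}_v\,\bbE\nu_0(Q-v)\le\frac{Cr^2}{\eps n\rho}\,\eps n=\frac{Cr^2}\rho .
\]
Let $(F',\bar\nu')$ be an independent copy of $(F,\bar\nu)$, and let $O_r=\sum_Q\bar\nu(Q)\bar\nu'(Q)$. Then $\bbE O_r\le Cmr^2/\rho$, and $O_r\le CmrM_r$ w.o.p.\ by \eqref{eq:L2}. Therefore, for all dyadic $r$,
\begin{equation}\label{eq:overlap}
\|O_r\|_2\le CmrM_r\,(1\wedge r/\rho)^{1/2}.
\end{equation}

\emph{Step 2: hypercontractivity.} Let $q\ge2$ be a power of two, and let $\cO_t$ be the Ornstein--Uhlenbeck semigroup of $(\psi,\xi)$. We use the identity
\[
\Var(F^{q/2})=\int_0^\infty e^{-t}\,\bbE\big|\cO_{t/2}\mD(F^{q/2})\big|^2\,\md t .
\]
By \eqref{eq:coarse}, the derivative in $\psi$ contributes at most $C\|F\|_q^{q-2}mL$. Put $X_Q=|F|^{q/2-1}\bar\nu(Q)$. By \eqref{eq:Gs}, the derivative in $\xi$ contributes at most
\begin{equation}\label{eq:fine}
C\sum_{r\text{ dyadic}}\frac{1\wedge w/r}{r}\int_0^\infty e^{-t}\sum_Q\|\cO_{t/2}X_Q\|_2^2\,\md t .
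\end{equation}
Nelson's hypercontractive inequality and interpolation give, with $\theta=\tanh(t/2)$,
\[
\|\cO_{t/2}X_Q\|_2\le\|X_Q\|_{1+e^{-t}}\le\|X_Q\|_1^\theta\,\|X_Q\|_2^{1-\theta}.
\]
By \eqref{eq:L2}, $\sum_Q\|X_Q\|_2^2\le C\|F\|_q^{q-2}mrM_r$. By the Cauchy--Schwarz inequality,
\[
\sum_Q\|X_Q\|_1^2=\bbE\big[|FF'|^{q/2-1}O_r\big]\le\|F\|_q^{q-2}\,\|O_r\|_2 .
\]
Apply H\"older's inequality to the sum over $Q$, insert \eqref{eq:overlap} and integrate over $t$. This bounds \eqref{eq:fine} by
\[
C\|F\|_q^{q-2}\,m\sum_{r\text{ dyadic}}\frac{(1\wedge w/r)\,M_r}{1+\log_+(\rho/r)} .
\]
The ranges $r\le r_0$ and $r>w$ contribute $O(1)$ to the sum. The range $r_0<r\le\rho$ contributes $O(L)$, and the range $\rho<r\le w$ contributes $O(1+\log(1/\eps))$. Altogether,
\[
\|F\|_q^q\le\big(\bbE F^{q/2}\big)^2+C\|F\|_q^{q-2}\,m\big(L+\log(1/\eps)\big).
\]
The first term vanishes for $q=2$, and the lemma follows by induction over powers of two.
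\end{proof}

\subsection{Renormalization}\label{sec:renorm}
\begin{proof}[Proof of Proposition~\ref{prop:main}]
We may assume that $q\ge32$.

(i) For $0<\kappa\le1$ let $J(\kappa)=\sup\{\|U_\kappa(a)\|_q:|a|_*\le3\Delta-2\kappa\}$. Let $\eta\le1/8$ be a small constant, let $\kappa\ge n^{-1/10}$, and put $\eps=\eta\kappa/20$. Cover $\cB_{\kappa/8}(a)$ and $\cB_{\kappa/8}(a+\kappa x)$ by at most $C\eta^{-3}$ boxes $\cB_\eps(a_i)$ and $\cB_\eps(b_j)$ respectively, with centres in the sets being covered. Put $a_i^+=a_i+\eta\kappa x$ and $b_j^-=b_j-\eta\kappa x$.

The gates in the definition of $\bar R_\eps(a_i^+,b_j^-)$ lie in $\cB_{\eta\kappa/8}(a_i^+)$ and $\cB_{\eta\kappa/8}(b_j^-)$. For each shift $v$, we can travel from any point of $\cB_\eps(a_i)$ to any point of $\cB_\eps(b_j)$ through a minimizing pair of points of these gates. Averaging over $v$ gives
\[
U_\kappa(a)\le\max_iU_{\eta\kappa}(a_i)+\max_{i,j}\bar R_\eps(a_i^+,b_j^-)_++\max_jU_{\eta\kappa}(b_j^-).
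\]
Write $b_j^--a_i^+=\tau x+z$. Then $\kappa/2\le\tau\le5\kappa/4$ and $|z|_S\le\kappa/4$. By \eqref{eq:F1} and \eqref{eq:H},
\[
\bbE\bar R_\eps(a_i^+,b_j^-)\le\hat h(b_j^--a_i^+)+C\le CA\sqrt{\kappa n},
\]
and Lemma~\ref{lem:gates} controls the fluctuation of this variable. The points $a_i$ and $b_j^-$ have norm at most $3\Delta-2\eta\kappa$. Fix $\eta$ so small that $2(C\eta^{-3})^{1/q}\le\eta^{-1/4}$. We obtain
\[
J(\kappa)\le\eta^{-1/4}J(\eta\kappa)+C\sqrt{\kappa n}\,\big(A+\sqrt{\log(1/\kappa)}\big).
\]

Start from $\kappa\ge\Delta^{-2}$, and iterate until the scale first drops to some $\kappa'<n^{-1/10}$. The Gaussian parts of the increments of $\ell$ at that scale have variance at most $C\kappa'n\log n$. Together with \eqref{eq:crude} and \eqref{eq:F1}, this gives $J(\kappa')\le C\sqrt{\kappa'n}\log^2n$. Hence
\[
J(\kappa)\le C\sqrt{\kappa n}\,\Big((\kappa'/\kappa)^{1/4}\log^2n+\sum_{j\ge0}\eta^{j/4}\big(A+\sqrt{\log(1/\kappa)+j}\big)\Big).
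\]
Since $\log(1/\kappa)\le CL\le CA^2$, the right-hand side is at most $CA\sqrt{\kappa n}$.

(ii) Put $\kappa=20\eps$ and $\bar R=\bar R_\eps(a-\kappa x,b+\kappa x)$. For $a'\in\cB_\eps(a)$ and $b'\in\cB_\eps(b)$, the triangle inequality and averaging over $v$ give
\begin{align*}
\bar R&\le U_\kappa(a-\kappa x)+R(a',b')+U_\kappa(b),\\
R(a-2\kappa x,b+2\kappa x)&\le U_\kappa(a-2\kappa x)+\bar R+U_\kappa(b+\kappa x).
\end{align*}
By the second inequality and (i), $\bbE\bar R\ge\hat h(b-a+80\eps x)-CA\sqrt{\eps n}$. Lemma~\ref{lem:gates}, with $1$ in place of $\kappa$, gives $\|\bar R-\bbE\bar R\|_q\le C\sqrt{nL}$. By the first inequality, the claim holds with
\[
Y=|\bar R-\bbE\bar R|+U_\kappa(a-\kappa x)+U_\kappa(b)+CA\sqrt{\eps n}.\qedhere
\]
\end{proof}

\section{Strict convexity and applications}\label{sec:convex}
Throughout this section $A=CL^{5/9}$, as fixed after Proposition~\ref{prop:mean}.

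\subsection{Competing routes}
The next proposition says that a direction which is almost as fast as $x$ cannot have a much smaller width.

\begin{prop}\label{prop:ends}
Let $n=\mu(x)$ be large and $w(x)\ge n^{3/4}$. Suppose that $\mu(y)\in[n/2,2n]$ and that $\cE(y)\le7\sqrt n$ in the frame of $x$. Then $w(y)\ge e^{-CA}w(x)$.
\end{prop}

To prove it, we choose one of several routes by looking only at the large scales of the field. The following lemma shows that the linear gain from this choice is retained.

\begin{lemma}\label{lem:select}
Let $2\le k\le n$. For $i\le k$ let $v_i\in\bbZ^3$, and let $y_i$ satisfy $\mu(y_i)\in[n/2,2n]$. Let $\phi=\psi+\xi$ be the decomposition at a scale $s$ such that $s\ge\Delta\sqrt n$ and $s\ge kA^2\max_iw(y_i)$. Put
\[
\Lambda_i=\beta\mu(y_i)\int_0^1\psi(v_i+\fl{ty_i})\,\md t .
\]
Then
\[
\bbE\min_i\big(T(v_i,v_i+y_i)-h(y_i)\big)\le\bbE\min_i\Lambda_i+C\sqrt{n\log k}.
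\]
\end{lemma}

\begin{proof}
The variables $F_i(\psi,\xi)=T(v_i,v_i+y_i)-h(y_i)-\Lambda_i$ are centred. Let $\cD_i$ be the variable given by Corollary~\ref{cor:conf} for $y_i$, translated by $v_i$. By Lemma~\ref{lem:pot}-(ii), the derivative in $\psi$ satisfies w.o.p.
\[
|\mD_\psi F_i|^2\le Cn\Big(1+\frac{w(y_i)\cD_i+\Delta\sqrt n}{s}\Big).
\]
Since $\sum_iw(y_i)\,\bbE\cD_i\le Cs$, we get $\bbE\max_i|\mD_\psi F_i|\le C\sqrt n$.

Let $I$ be the first index minimizing $\Lambda_i$, and let $\psi'$ be an independent copy of $\psi$. As $I$ is independent of $(\psi',\xi)$, we have $\bbE F_I(\psi',\xi)=0$. Applying \eqref{eq:G2} conditionally on $\xi$ gives $\bbE F_I(\psi,\xi)\le C\sqrt{n\log k}$. Bounding the minimum by its value at $I$ proves the lemma.
\end{proof}

We combine this with Sudakov's inequality \cite[Theorem~3.18]{LT}: if $\Lambda_1,\dots,\Lambda_k$ are centred and jointly Gaussian, and $\Var(\Lambda_i-\Lambda_j)\ge\varsigma^2$ for $i\ne j$, then $\bbE\min_i\Lambda_i\le-c\varsigma\sqrt{\log k}$.

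\begin{proof}[Proof of Proposition~\ref{prop:ends}]
Let $k=\lceil e^{C_3A}\rceil$ for a large constant $C_3$, and suppose that $w(y)\le w(x)/k^4$. We work in the frame of $x$. Choose $z\in S$ with $|z|\ge cw(x)$, and put
\[
v_i=\Big\lfloor\frac{iz}{40k}\Big\rfloor,\qquad1\le i\le k .
\]
Then $v_i\in\cB_{1/20}(0)$ and $|p\cdot v_i|\le C$.

By \eqref{eq:F2}, $|y|_*\le C$. Proposition~\ref{prop:main}-(ii) for the pair $(0,y)$ and $\eps=1/20$ gives
\[
\bbE\min_iR(v_i,v_i+y)\ge-CA\sqrt n .
\]
As $|p\cdot v_i|\le C$, the variable $\max_i|\ell(v_i+y)-\ell(v_i)-\ell(y)|$ has bounded mean. Also $\bbE\ell(y)=p\cdot y\ge h(y)-CA\sqrt n$. Hence
\begin{equation}\label{eq:nogain}
\bbE\min_iT(v_i,v_i+y)\ge h(y)-CA\sqrt n .
\end{equation}

Now apply Lemma~\ref{lem:select} with $y_i=y$ and $s=w(x)/k^2$. Its hypotheses hold because $A^2\le k\le\log n$ for large $n$. Since $p\cdot z=0$ and $p\cdot y\ge c|y|$, the lines $v_i+\bbR y$ are at mutual distance at least $cw(x)/k=cks$. By Lemma~\ref{lem:pot}-(i), $\Var(\Lambda_i-\Lambda_j)\ge cn\log k$ for $i\ne j$. Sudakov's inequality then gives
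\[
\bbE\min_iT(v_i,v_i+y)\le h(y)-c\sqrt n\log k+C\sqrt{n\log k}.
\]
This contradicts \eqref{eq:nogain} if $C_3$ is large enough.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:convex}}
Let $\delta$ be small, let $N=\delta^{-2}$, and let $a,b$ attain the maximum in \eqref{eq:omega}. Put $x=N(a+b)/2$ and $y=Na$. Then $n=\mu(x)\in[N-\sqrt N,N]$ and $\mu(y)\in[N-2\sqrt N,N]$. In the frame of $x$,
\[
\cE(y)\le\cE(Na)+\cE(Nb)\le2N-2p\cdot x\le7\sqrt n .
\]
Hence $\tau(y)=1+O(n^{-1/2})$, and $|y|_*\le C$ by \eqref{eq:F2}. It follows that
\begin{equation}\label{eq:wx}
N\omega(\delta)=2|y-x|\le Cw(x).
\end{equation}

By Lemma~\ref{lem:frame} applied to $y$, there exists $z$ with $|z|\ge cw(y)$ such that $a_\pm=a\pm z/N$ satisfy $\mu(a_\pm)\le1+\delta$. The two numbers $\mu((a_\pm+b)/2)$ are at most $1+\delta$, and their sum is at least $2-2\delta$. So each is at least $1-3\delta$. After dividing $a_\pm$ and $b$ by $1+\delta$, definition \eqref{eq:omega} gives $|a_\pm-b|\le(1+\delta)\omega(4\delta)$. By the parallelogram identity,
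\begin{equation}\label{eq:parallelogram}
\omega(\delta)^2+c\,\frac{w(y)^2}{N^2}\le(1+\delta)^2\,\omega(4\delta)^2 .
\end{equation}

If $w(x)<n^{3/4}$, then $\omega(\delta)\le C\sqrt\delta$ by \eqref{eq:wx}. Otherwise Proposition~\ref{prop:ends} and \eqref{eq:wx} give $w(y)/N\ge e^{-CA}\omega(\delta)$. Since $\delta$ is much smaller than $e^{-CA}$, we conclude from \eqref{eq:parallelogram} that for all small $\delta$,
\[
\omega(\delta)\le C\sqrt\delta\qquad\text{or}\qquad\omega(\delta)\le\Big(1-\exp\big(-C(\log\log\tfrac1\delta)^{5/9}\big)\Big)\,\omega(4\delta).
\]
Apply this to all $\delta_j=4^j\delta$ in $[\delta,\sqrt\delta]$. If the first alternative holds for one of them, then $\omega(\delta)\le C\delta^{1/4}$ by monotonicity. If not, the second alternative can be iterated at least $c\log(1/\delta)$ times. Both cases give \eqref{eq:modulus}. In particular $\omega(0)=0$, which is strict convexity.\qed

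\subsection{The central limit theorem and its consequences}
For $z\in S$, the points $(x\pm z)/(n+\sqrt n)$ are allowed in \eqref{eq:omega} with $\delta=n^{-1/2}$. Thus $w(x)\le Cn\,\omega(n^{-1/2})$, and Theorem~\ref{thm:convex} gives
\begin{equation}\label{eq:narrow}
\log\frac n{w(x)}\ge(\log n)^{1-o(1)}\qquad\text{uniformly over }\mu(x)=n .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:clt}-(ii) and (iii)]
The field $P_{w^2}*\phi$ has covariance $G_{>\sqrt2w}$. By Lemma~\ref{lem:pot}-(i), the centred Gaussian variable $\beta\mu(x)\bar\phi(x)$ therefore has variance $\sigma(x)^2+O(|x|)$. The bounds on $\sigma(x)$ follow from \eqref{eq:narrow} and $w(x)\ge1$. They show that the error in \eqref{eq:expansion} is $o(\sigma(x))$ in every $L^q$, which proves (ii).

For (iii), let $u$ be a point of the limit shape at maximal Euclidean distance $r$ from some point $o$, and let $x=nu$. For $z\in S$ both points $(x\pm z)/(n+\sqrt n)$ are within distance $r$ of $o$, while their midpoint is at distance $r-O(n^{-1/2})$. The parallelogram identity gives $w(x)=O(n^{3/4})$, so $\sigma(x)^2$ has order $n\log n$. Such points $u$ are dense in the boundary of the limit shape. Indeed, if $\mathbf n$ is an outer normal at a boundary point $u_0$, then by strict convexity the points farthest from $-M\mathbf n$ converge to $u_0$ as $M\to\infty$.
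\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:app}]
(i) By the Borel--Cantelli lemma, \eqref{eq:crude} holds almost surely for all large integers $n$. Let $y$ precede $x$ on a geodesic from $0$, with $\mu(x),\mu(y)\in[n,4n]$. Then
\[
\mu(x+y)\ge2\mu(x)-\mu(x-y)\ge\mu(x)+\mu(y)-C\sqrt n\log^2n .
\]
It follows that $\mu(x/\mu(x)+y/\mu(y))\ge2-n^{-1/3}$, so the two normalized points are within distance $\omega(n^{-1/3})$ of each other. By \eqref{eq:modulus}, these distances are summable over dyadic $n$. Hence the normalized points of a geodesic from $0$ that lie outside $B(n)$ have diameter tending to $0$ as $n\to\infty$, uniformly over all such geodesics. So every ray from $0$ has an asymptotic direction, and by stationarity so does every ray. For the same reason, any subsequential limit of geodesics from $0$ to $Nu$, as $N\to\infty$, is a ray with direction $u$.

(ii) Apply \eqref{eq:G2} to the variables $\pm(T(0,x)-h(x))$ with $\mu(x)\le n$, of which at most $Cn^3$ are distinct. With Lemma~\ref{lem:energy} and Proposition~\ref{prop:mean}, this gives the upper bound $C\sqrt n\log n$.

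For the lower bound let $K=n/\sup_{\mu(x)=n}w(x)$, so that $K\le C\sqrt n$ and $\log K\ge(\log n)^{1-o(1)}$ by \eqref{eq:narrow}. Let $k=\lceil K^\eta\rceil$ for a small constant $\eta>0$. Choose $y_1,\dots,y_k$ with $\mu(y_i)=n$ and pairwise angles in $[1/k,1]$. Lemma~\ref{lem:select} applies with $v_i=0$ and $s=n/\sqrt K$. By Lemma~\ref{lem:pot}-(i), $\Var\Lambda_i\ge cn\log K$, while for $i\ne j$,
\[
\bbE[\Lambda_i\Lambda_j]\le Cn^2\int_0^1\!\!\int_0^1\frac{\md t\,\md t'}{1+|ty_i-t'y_j|}\le Cn\log k .
\]
For small $\eta$ we get $\Var(\Lambda_i-\Lambda_j)\ge cn\log K$. Sudakov's inequality, Lemma~\ref{lem:select} and Proposition~\ref{prop:mean} now give $\bbE\min_i(T(0,y_i)-n)\le-c\sqrt n\log K$, which is the required lower bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} K.~S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25 (1997).

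\bibitem{AP} S.~Andres and A.~Pr\'evost. First passage percolation with long-range correlations and applications to random Schr\"odinger operators. arXiv:2112.12096.

\bibitem{AB} S.~Armstrong and A.~Bou-Rabee. Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124.

\bibitem{ADH} A.~Auffinger, M.~Damron and J.~Hanson. \emph{50 years of first-passage percolation}. University Lecture Series 68, Amer. Math. Soc., 2017.

\bibitem{BSS} R.~Basu, V.~Sidoravicius and A.~Sly. Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier. arXiv:2604.01214.

\bibitem{BKS} I.~Benjamini, G.~Kalai and O.~Schramm. First passage percolation has sublinear distance variance. \emph{Ann. Probab.} 31 (2003).

\bibitem{Ca} L.~A. Caffarelli. Boundary regularity of maps with convex potentials. \emph{Comm. Pure Appl. Math.} 45 (1992).

\bibitem{Ch} S.~Chatterjee. \emph{Superconcentration and related topics}. Springer, 2014.

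\bibitem{CD} S.~Chatterjee and P.~S. Dey. Central limit theorem for first-passage percolation time across thin cylinders. \emph{Probab. Theory Related Fields} 156 (2013).

\bibitem{CGGK} J.~T. Cox, A.~Gandolfi, P.~S. Griffin and H.~Kesten. Greedy lattice animals I: upper bounds. \emph{Ann. Appl. Probab.} 3 (1993).

\bibitem{DEP} B.~Dembin, D.~Elboim and R.~Peled. Minimal surfaces in strongly correlated random environments. arXiv:2504.10379.

\bibitem{De} V.~Dewan. Variance bounds for Gaussian first passage percolation. arXiv:2108.13916.

\bibitem{ELR} G.~Ewald, D.~G. Larman and C.~A. Rogers. The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space. \emph{Mathematika} 17 (1970).

\bibitem{HM} O.~H\"aggstr\"om and R.~Meester. Asymptotic shapes for stationary first passage percolation. \emph{Ann. Probab.} 23 (1995).

\bibitem{Ke} H.~Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3 (1993).

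\bibitem{KZ} H.~Kesten and Y.~Zhang. A central limit theorem for ``critical'' first-passage percolation in two dimensions. \emph{Probab. Theory Related Fields} 107 (1997).

\bibitem{La} H.~Lacoin. Influence of spatial correlation for directed polymers. \emph{Ann. Probab.} 39 (2011).

\bibitem{Lal} S.~P. Lalley. Strict convexity of the limit shape in first-passage percolation. \emph{Electron. Commun. Probab.} 8 (2003).

\bibitem{LL} G.~F. Lawler and V.~Limic. \emph{Random walk: a modern introduction}. Cambridge University Press, 2010.

\bibitem{LT} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach spaces}. Springer, 1991.

\bibitem{Ne} C.~M. Newman. A surface view of first-passage percolation. In \emph{Proceedings of the International Congress of Mathematicians (Z\"urich, 1994)}. Birkh\"auser, 1995.

\bibitem{OAI} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, 2026, github.com/openai/math.

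\bibitem{Pi} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and analysis (Varenna, 1985)}, Lecture Notes in Math. 1206. Springer, 1986.

\bibitem{Pr} A.~Pr\'evost. First passage percolation, local uniqueness for interlacements and capacity of random walk. arXiv:2309.03880.

\bibitem{Ta} M.~Talagrand. On Russo's approximate zero-one law. \emph{Ann. Probab.} 22 (1994).

\end{thebibliography}

\end{document}
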